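\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\sP}{\mathsf P}
\newcommand{\sG}{\mathsf G}
\newcommand{\sm}{\mathsf m}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{O_{\prec}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
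\newtheorem{Rem}[Th]{Remark}

\begin{document}
\title{The Forrester--Haldane law for non-integrable log-gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider particles on the line with pair potential $-\beta\log|x|+W(x)$, where $W$ is any smooth even function with compact support. The case $W=0$ is the Sine$_\beta$ process. For every $\beta>0$ and every $W$, we prove that the truncated two-point function is
$-1/(\beta\pi^2r^2)+\mathfrak a\cos(2\pi r)/r^{4/\beta}$ to leading order.

The same law holds for all local observables, and the decay exponent $\min(2,4/\beta)$ is always attained. The Berezinskii--Kosterlitz--Thouless change of behavior at $\beta=2$ is therefore universal. No smallness or convexity is assumed and no matrix model is used. The proof rests on a coupling which exchanges long pieces of two configurations at bounded entropy cost.
\end{abstract}

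\maketitle
\tableofcontents

\section{Introduction}
\subsection{Log-gases and harmonic fluids}
Fix $\beta>0$ and an even function $W\in C_c^\infty(\R)$. Consider $N$ particles on the circle $\R/N\Z$ with law
\begin{equation}\label{eq:model}
\P_N\ \propto\ \prod_{i<j}\Big|2\sin\frac{\pi(x_i-x_j)}{N}\Big|^{\beta}e^{-W(x_i-x_j)}\prod_i\dd x_i ,
\end{equation}
viewed as a periodic point process on $\R$. The pair potential is $V(x)=-\beta\log|x|+W(x)$ and the density is one. Other densities are obtained by rescaling $W$.

\subsubsection*{The prediction}
Haldane's theory \cite{Hal} describes a one-dimensional fluid at large distances by a single Gaussian field. A local observable then couples to the gradient of this field and to its complex exponentials. For log-gases this led Forrester (see \cite[Chapter 13]{For} and the survey \cite{Lew}) to predict a truncated two-point function of order $r^{-2}$ for $\beta<2$, and an oscillation of order $r^{-4/\beta}$ for $\beta>2$. The change at $\beta=2$ is called the Berezinskii--Kosterlitz--Thouless (BKT) transition of the log-gas. The heuristic uses only the behavior of $V$ at infinity. It thus predicts exponents which do not depend on $W$.

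\subsubsection*{The integrable approach: Sine$_\beta$}
For $W=0$ the limit of \eqref{eq:model} is the Sine$_\beta$ process \cite{KS,VV}, here with intensity one. Dumaz and Malvy \cite{DM} used the Brownian carousel to show that its averaged truncated correlations of every order decay polynomially, with an exponent $c\beta/(1+\beta^2)$. Qu and Valk\'o \cite{QV} represented the two-point function by a diffusion and bounded it pointwise, with the predicted order for $\beta\ge4$. From this representation Assiotis \cite{A1} obtained the leading term of the two-point function for all $\beta$. A formula for all correlation functions is given in \cite{AN}. These methods come from random matrix models and are not available when $W\ne0$.

\subsubsection*{The Gibbsian approach}
Sine$_\beta$ solves the canonical DLR equations \cite{DHLM}. It is the only stationary minimizer of the free energy \cite{EHL}, and the only DLR solution in natural classes \cite{A2,CL}. These results concern $W=0$ and give no asymptotics. Boursier \cite{Bou} proved decay of gap correlations for Riesz gases, using the convexity of the energy. In \cite{GV} the pair interaction is modified at the macroscopic scale, which leaves the local limit unchanged. A microscopic $W$ does change the local process. It may make $V$ non-convex, and may for instance bind the particles into pairs or larger clusters.

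\subsection{Main results of the paper}
Throughout, $\gamma:=\min(1,2/\beta)$.

\subsubsection*{Two-point correlation function}
\begin{Th}[Universal Forrester--Haldane law]\label{th:1}
For every $\beta>0$ and every even $W\in C_c^\infty(\R)$, the processes $\P_N$ converge to a stationary point process $\P$ of intensity one. Its truncated two-point function $\rho_T^{(2)}(r)=\rho^{(2)}(0,r)-1$ is smooth for $r>0$. There is $\mathfrak a=\mathfrak a(\beta,W)\ge0$ such that, as $r\to\infty$,
\[
\rho_T^{(2)}(r)=-\frac1{\beta\pi^2r^2}+\mathfrak a\,\frac{\cos(2\pi r)}{r^{4/\beta}}+O\big(r^{-2\gamma}e^{-\sqrt{\log r}}\big).
\]
\end{Th}
The second term is absorbed by the error when $\beta<2$, and the first when $\beta>2$.

\subsubsection*{General local observables}
A \emph{local observable} is a real measurable function of the configuration in a bounded interval, bounded by a polynomial in the number of points there. Let $\tau_r$ be the translation of configurations by $-r$.

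\begin{Th}[Exact decay of all local correlations]\label{th:2}
For every $\beta$ and $W$ there are linear functionals $A$ (complex) and $B$ (real) on local observables such that, under $\P$,
\[
\Cov(F,G\circ\tau_r)=-\frac{B(F)B(G)}{\beta\pi^2r^2}+\frac{2\Re\big(\overline{A(F)}A(G)e^{2\pi ir}\big)}{r^{4/\beta}}+O\big(r^{-2\gamma}e^{-\sqrt{\log r}}\big).
\]
If $\beta\le2$, then $B$ takes the value $1$ on the number of points in $[0,1]$. If $\beta\ge2$, then $A$ is not identically zero.
\end{Th}

Thus, whatever $W$ is, the slowest local correlations decay exactly as $r^{-\min(2,4/\beta)}$. They oscillate exactly when $\beta\ge2$, and always with the mean spacing as period, even if the particles form clusters. Taking for $F$ and $G$ products of numbers of points in intervals gives the leading asymptotics of the partially truncated $k$-point functions studied in \cite{DM}.

\begin{Rem}[The amplitude]\label{rem:amp}
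We do not compute $\mathfrak a$, and we do not exclude that it vanishes for some $W$. For $\beta\ge2$ it is continuous in $W$, for the smooth topology with supports in a fixed compact set. By \cite[Theorem 1.1]{A1}, $\mathfrak a(\beta,0)=2\Gamma(1+2/\beta)^2(2\pi)^{-4/\beta}$. Hence $\mathfrak a>0$ on an open set containing $W=0$. This value is not used elsewhere in the paper.
\end{Rem}

\section{Strategy of proof and proof of the theorems}
\subsection{States and the loop equation}
We identify a configuration $X$ with its counting measure. Set $\nu=X-\dd x$ and let $h$ be the primitive of $\nu$ with $h(0)=0$. Particles are labelled increasingly. Their displacements $u_j=x_j-j$ are interpolated linearly to a function $u$ on $\R$. We write $\la x\ra=1+|x|$ and $f[x,y]=(f(x)-f(y))/(x-y)$. The Hilbert transform is $\cH f=\mathrm{p.v.}\,\frac1{\pi x}*f$, and $|\nabla|f=(\cH f)'$. With $w(x)=-xW'(x)$ and a constant $L$ fixed in Section \ref{sec:apriori}, put
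\[
\Pi_i=\frac12\sum_{j\ne i}w(x_j-x_i),\qquad q_i=\sum_{j\ne i}v(x_j-x_i),\qquad v(x)=\frac12\log\Big(1+\frac{L^2}{x^2}\Big).
\]
The variable $\Pi_i$ is the local pressure due to $W$. The number of particles within a fixed distance of $x_i$ is $O(1+q_i)$. A \emph{bump of scale} $d\ge1$ is a smooth function supported in an interval of length $d$ with $|f^{(k)}|\le d^{-k}$ for $k\le4$.

Let $\cF_J$ be generated by the configuration outside an interval $J$ and the number of points in $J$. We abbreviate $\cF_m=\cF_{[-m,m]}$. A \emph{state} is a stationary point process such that:
\begin{itemize}
\item[(S1)] given $\cF_J$, the points in $J$ have the Gibbs density for the potential $V$, the force from the exterior being summed over $[-D,D]$ with $D\to\infty$;
\item[(S2)] $\E\sum_{x_i\in[0,1]}e^{\beta q_i/2}\le C$, and $\|\nu(f)\|_{L^p}\le Cp^3$ for all bumps $f$ and $p\ge1$.
\end{itemize}

\begin{Prop}[Existence]\label{prop:exist}
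The sequence $(\P_N)$ is tight and its limit points are states.
\end{Prop}

From now on $\P$ is an arbitrary state. For $\varphi\in C_c^\infty$ supported inside $J$, let $D_\varphi=\sum_i\varphi(x_i)\partial_{x_i}$. Integration by parts gives the loop equation
\begin{equation}\label{eq:loop}
\E[D_\varphi Y\mid\cF_J]=-\E\big[Y\,\cW[\varphi]\mid\cF_J\big],
\end{equation}
where $\cW[\varphi]=\sum_i\varphi'(x_i)-\sum_{i<j}(\varphi(x_i)-\varphi(x_j))V'(x_i-x_j)$. Writing $X=\dd x+\nu$, we get
\begin{equation}\label{eq:W}
\begin{split}
\cW[\varphi]={}&\beta\pi\int h\,|\nabla|\varphi+\sum_{i<j}\varphi[x_i,x_j]\,w(x_j-x_i)\\
&+\frac\beta2\iint h(x)h(y)\,\partial_x\partial_y\varphi[x,y]\,\dd x\dd y+\Big(1-\frac\beta2\Big)\nu(\varphi').
\end{split}
\end{equation}
The first term equals $-\beta\pi\,\nu(\cH\varphi)$.

\subsection{Good configurations}\label{sec:good}
Fix a large $r$ and put $T=\log r$. We write $a\prec b$, or $a=\Op(b)$, if $|a|\le T^Cb$, and $\lesssim$ for inequalities up to a constant. Constants never depend on $r$. Quantities which are $O(r^{-k})$ for all $k$ are \emph{negligible} and are omitted. A number $M$ is \emph{admissible for} $n\le r^{3/2}$ if
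\[
T^{1/2}\le\log M\le\log n/(\log T)^2 .
\]
A quantity is \emph{$M$-small} if it is $O(M^{-k})$ for all $k$. Scales are rounded to integers when necessary.

A configuration is \emph{regular} if
\[
|h(x)|+\max_{|x_i-x|\le1}q_i\le(T+\log\la x\ra)^{C_0}\qquad\text{for all }x .
\]
A dyadic decomposition and (S2) give $\|h(x)\|_{L^p}\lesssim p^3\log(2+|x|)$. Hence regularity with $C_0=40$ fails with probability at most $e^{-T^{10}}$. Images of such configurations under the deformations used below are regular with a larger fixed $C_0$. On regular configurations, for a bump $\varphi$ of scale $d$ in $[-r^2,r^2]$, formula \eqref{eq:W} gives
\begin{equation}\label{eq:Wreg}
\cW[\varphi]=\beta\pi\int h\,|\nabla|\varphi+\sum_i\varphi'(x_i)\Pi_i+\Op(1/d),\qquad\cW[\varphi]\prec1 .
\end{equation}
It also shows that rearranging $m$ consecutive particles, between two regular configurations, changes $\cW[\varphi]$ by $\Op(m/d)$.

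For real $a<b$, the \emph{block} $(a,b)$ consists of the labels in $[a+1,b-1]$. The two adjacent particles are its \emph{walls}. Its \emph{boundary condition} $\xi$ is the labelled set of all particles outside the block, and $\P_\xi$ is the conditional law. The boundary condition determines $u$ outside the interval $(a,b)$. A \emph{window} is an interval $[-m,m]$ or $s+[-m,m]$, with $m\le r^2$ an integer and $s$ a fixed real number.

Suppose that an event of regular configurations fails with probability $p$. By Markov's inequality, outside probability $e^{2T^2}p$ the configuration lies in this event and the following holds: resampling any one window, or any one block in $[-r^2,r^2]$, returns to the event with probability at least $1-e^{-T^2}$. We call the passage to this smaller event a refinement. We start from regularity with $C_0=40$, refine $O(T^2)$ times in all, and intersect once with an event of probability at least $1-e^{-T^{10}}$. \emph{Good} means belonging to the current event, and a boundary condition is good if it comes from a good configuration. Thus every estimate proved on good configurations can afterwards be used under the conditional laws of good boundary conditions, up to negligible errors. We do this without further comment.

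\subsection{Main steps of the proof}
A function on $\R$ is \emph{harmonic} in $I=(a,b)$ if $|\nabla|$ annihilates it there. The harmonic extension from $I^c$ is given by the Riesz probability kernel (see \cite{Lan})
\begin{equation}\label{eq:poisson}
\sP_I(y,t)=\frac1{\pi|t-y|}\sqrt{\frac{(y-a)(b-y)}{(t-a)(t-b)}},\qquad y\in I,\ t\notin I .
\end{equation}
For $I=(-R,R)$ we write $\sP_R$. The Green function vanishes outside $I$, equals
\begin{equation}\label{eq:green}
\sG_R(y,t)=\frac1\pi\log\frac{R^2-yt+\sqrt{(R^2-y^2)(R^2-t^2)}}{R|y-t|}
\end{equation}
inside, and satisfies $|\nabla|\sG_R(y,\cdot)=\delta_y-\sP_R(y,\cdot)$. Let $h^R$ be the harmonic extension of $h$ into $(-R,R)$. Define the \emph{phase} and the \emph{strain}
\[
\theta_R=h^R(0),\qquad\dot\theta_R=(h^R)'(0).
\]
Both $e^{2\pi i\theta_R}$ and $\dot\theta_R$ are $\cF_R$-measurable. On regular configurations $R\dot\theta_R\prec1$.

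\begin{Prop}[Gaussian fluctuations]\label{prop:clt}
Let $M$ be admissible for $R$. Let $g$ be a linear combination, with coefficients $O(M^k)$, of boundedly many functions of the following forms: $\sP_I(y,\cdot)$, or $|I|\partial_y\sP_I(y,\cdot)$, or $|I|^{-1}$ times a bump of scale $|I|$ in $I$. Here $I\subset[-R/2,R/2]$ has length at least $R/M$ and midpoint $y$. Then on good configurations
\[
\E\Big[e^{i\int g\,(h-h^R)}\Bigm|\cF_R\Big]-\exp\Big(-\frac{\la g,\sG_Rg\ra}{2\beta\pi}\Big)\quad\text{is $M$-small.}
\]
\end{Prop}

We say that $F$ is an \emph{observable of radius} $r_0$, where $1\le r_0\le re^{-T^{0.9}}$, if it depends only on the points in $[-r_0,r_0]$, if $|F|\le(r+X([-r_0,r_0]))^C$, and if $\E[|F|\mid\cF_{r_0}]\prec1$ on regular configurations. It may depend on $r$. We set $F_m=\E[F\mid\cF_m]-\E F$. The next statement is the rigorous form of Haldane's ansatz.

\begin{Prop}[Expansion of an observable]\label{prop:ope}
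Let $F$ be an observable of radius $r_0$. Put $\Omega(m)=e^{2T^{0.6}}(r_0/m)^\gamma$, $R=re^{-T^{0.7}}$ and $\lambda=e^{T^{0.8}}$. On good configurations $|F_m|\le\Omega(m)$ for $r_0\le m\le r$, and
\[
F_R=c_0\dot\theta_R+2\Re\big(c_1e^{2\pi i\theta_R}\big)+\Op\big(\Omega(R)\lambda^{-\gamma}\big).
\]
The coefficients are deterministic, with $|c_0|\lesssim R\,\Omega(R)\lambda^{\gamma-1}$ and $|c_1|\lesssim\Omega(R)\lambda^{\gamma-2/\beta}$.
\end{Prop}

Both propositions come from a gluing construction. We \emph{unfold} a block by the harmonic extension of the exterior displacement. The unfolded laws for two boundary conditions then differ only through the pressure (Section \ref{sec:unfold}). Without knowing anything about the pressure, we show that this difference costs a bounded entropy, on average over the endpoints of the block (Section \ref{sec:glue}). The reason is that the remaining term is an antisymmetric kernel tested against a covariance. Gluing at successive scales gives a law of large numbers for the pressure, hence Proposition \ref{prop:clt} (Section \ref{sec:pressure}). Gluing many times in a thin layer then erases everything except the phase and the strain (Section \ref{sec:ope}).

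Several ingredients are adapted from earlier work. We use the isotropic averaging of Thoma \cite{Tho}, the moment method of Bourgade, Mody and Pain \cite{BMP}, the loop equation proof of the central limit theorem of Johansson \cite{Joh}, and changes of variables as in \cite{BFG,Shc}. That bounded relative entropy excludes phase coexistence goes back to \cite{BLP}, and exchanging pieces of two samples is in the spirit of \cite{She}.

One elementary estimate is used throughout. A function $Y$ has \emph{modulus $\sigma$ at scale $n$} on a set $E$ of configurations if $|Y(X)-Y(\hat X)|\le\sigma m/n$ whenever $m\ge1$ and $X,\hat X\in E$ differ only by a rearrangement in $[-m,m]$.

\begin{Lemma}[Covariance bound]\label{lem:cov}
Let $F$ be an observable of radius $r_0$. Suppose that $|F_m|\le\Omega(m)=C_*(r_0/m)^\gamma$ on good configurations for $r_0\le m\le n$, where $C_*\ge1$. Condition on a good exterior of a window or block lying between $[-n/2,n/2]$ and $[-2n,2n]$. Let $E$ be a set of regular configurations with negligible complement. If $|Y|\le r^C$ and $Y$ has modulus $\sigma$ at scale $n$ on $E$, then $\Cov(F,Y1_E)\prec\sigma\Omega(n)$. If moreover $\sigma\le1$, tilting the conditional law by $e^Y1_E$ changes the mean of $F$ by $\Op(\sigma\Omega(n))$.
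\end{Lemma}
\begin{proof}
Decompose both variables into martingale differences along $\cF_m$, $m=2^kr_0$. The difference between the scales $m$ and $2m$ is $O(\Omega(m))$ for $F$ and $O(\sigma m/n)$ for $Y$. The covariance given $\cF_{r_0}$ is $\Op(\sigma r_0/n)$. Since $\gamma\le1$, the sum is $\Op(\sigma\Omega(n))$. For the last claim, $e^Y$ divided by its mean is of order one and has modulus $O(\sigma)$.
\end{proof}

\subsection{Proof of Theorems \ref{th:1} and \ref{th:2}}
\begin{Prop}\label{prop:two}
To each observable $F$ of radius $r_0$ one can attach $A_r(F)\in\mathbb C$ and $B_r(F)\in\R$ such that, for two such observables and all $s\in[r,4r]$,
\[
\Cov(F,G\circ\tau_s)=-\frac{B_r(F)B_r(G)}{\beta\pi^2s^2}+\frac{2\Re\big(\overline{A_r(F)}A_r(G)e^{2\pi is}\big)}{s^{4/\beta}}+O\Big(\Big(\frac{r_0}r\Big)^{2\gamma}e^{-T^{0.65}}\Big).
\]
One may take $A_r=0$ if $\beta<2$, and $B_r=0$ if $\beta>2$.
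\end{Prop}
\begin{proof}
Use the notation of Proposition \ref{prop:ope}, with $\Omega=\Omega(R)$ and $\mu=r/R$. Since $\Omega^2\mu^{-2\gamma}=e^{4T^{0.6}}(r_0/r)^{2\gamma}$, errors $\Op(\Omega^2\mu^{-2\gamma-c})$ with $c>0$ are acceptable. Let $J=[-R,R]$ and $J'=s+J$. Primes denote quantities attached to $J'$ and $G\circ\tau_s$. Then
\begin{equation}\label{eq:split}
\Cov(F,G\circ\tau_s)=\E[F_R\,G_R\circ\tau_s]+\E\Cov(F_R,G\circ\tau_s\mid\cF_{J'}).
\end{equation}

\emph{The first term.} Apply Proposition \ref{prop:clt} in the window of radius $R_*=re^{T^{0.95}}$. Up to errors $e^{-cT^{0.95}}$, the variables $\theta_R,R\dot\theta_R,\theta'_R,R\dot\theta'_R$ can be computed with a Gaussian field of covariance $(\beta\pi^2)^{-1}\log(2R_*/|x-y|)$, plus an independent constant. Moments of the strains are covered too, since $R\dot\theta_R\prec1$. Note that $h(s)\equiv-s$ modulo $1$, and that
\[
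\int\log|x-t|\,\sP_R(y,t)\dd t=\log|x-y|+\pi\sG_R(y,x).
\]
This gives
\begin{equation}\label{eq:gauss}
\E e^{2\pi i(\theta'_R-\theta_R)}=e^{2\pi is}\Big(\frac{2R}s\Big)^{4/\beta}(1+O(\mu^{-2})),\qquad
\E[\dot\theta_R\dot\theta_R']=-\frac{1+O(\mu^{-2})}{\beta\pi^2s^2}.
\end{equation}
The means of $e^{2\pi i(\theta_R+\theta_R')}$, $e^{2\pi i\theta_R}R\dot\theta'_R$ and $e^{2\pi i\theta'_R}R\dot\theta_R$ are $O(e^{-cT^{0.95}})$. Inserting Proposition \ref{prop:ope} gives the announced expression with $B_r=c_0$ and $A_r=(2R)^{2/\beta}c_1$. The bounds on $c_0,c_1$ justify the last sentence of the statement.

\emph{The second term.} Let $\cD=\sum_{x_i\in J}x_i$ and $\chi=\Cov(F,\cD\mid\cF_J)$. Lemma \ref{lem:cov} gives $\chi\prec R\Omega$. Let $X,\hat X$ be good and differ only in $s+[-m,m]\subset J'$. Put $t=\beta(\cD'(\hat X)-\cD'(X))/s^2$, so that $t\prec m/s^2$. On $J\times J'$ we have $\partial_x\partial_y\log|x-y|=s^{-2}+O(R/s^3)$. So the conditional law in $J$ for $\hat X$ is that for $X$ tilted by $e^{t\cD+Y}$, where $Y$ has modulus $\Op(\mu^{-3}m/R)$ at scale $R$. Expanding the exponential and using Lemma \ref{lem:cov},
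\begin{equation}\label{eq:dip}
F_R(\hat X)-F_R(X)=t\chi(X)+\Op(\Omega\mu^{-3}m/R),\qquad\chi(\hat X)-\chi(X)\prec R\Omega\mu^{-2}.
\end{equation}
Thus, as a function of the particles in $J'$, $F_R$ is a linear function of $\cD'$ up to a term of modulus $\Op(\Omega\mu^{-3})$. Lemma \ref{lem:cov} in $J'$ shows that the second term of \eqref{eq:split} is
\begin{equation}\label{eq:chichi}
\beta s^{-2}\,\E[\chi\chi']+\Op(\Omega^2\mu^{-3}).
\end{equation}

To evaluate $\chi$, use \eqref{eq:loop} with $Y=\cD'$ and a bump $\varphi\ge0$ in $J'$ of integral $\gtrsim R$. It gives $|\Cov(\cD',\cW[\varphi]\mid\cF_{J'})|\gtrsim R$. By \eqref{eq:Wreg}, for good $X$ there is therefore a good $\hat X$ with $|t|\ge T^{-C}R/s^2$. On $J'$, $\sP_R(0,\cdot)=R(\pi s^2)^{-1}(1+O(\mu^{-1}))$. Hence passing from $X$ to $\hat X$ changes $\theta_R$ by $-Rt/(\beta\pi)+\Op(\mu^{-3})$, and changes $R\dot\theta_R$ by $\Op(\mu^{-3})$. Comparing \eqref{eq:dip} with Proposition \ref{prop:ope} at $X$ and $\hat X$ yields
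\[
\chi=\frac{4R}\beta\Im\big(c_1e^{2\pi i\theta_R}\big)+\Op(R\Omega/\mu).
\]
The same holds for $\chi'$. By \eqref{eq:gauss}, the quantity \eqref{eq:chichi} is $\Op(\Omega^2\mu^{-2-\min(1,4/\beta)})$, which is acceptable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
A fixed local observable satisfies our assumptions for all large $r$. Compare Proposition \ref{prop:two} for $r$ and $2r$ on $s\in[2r,2r+1]$, where $1,\cos2\pi s,\sin2\pi s$ are linearly independent. The products $B_r(F)B_r(G)$ and $\overline{A_r(F)}A_r(G)$ change by $O(r_0^{2\gamma}e^{-T^{0.65}})$. So they converge along $r=2^k$, with error
\begin{equation}\label{eq:cauchy}
O\big(r_0^{2\gamma}e^{-\sqrt T}\big).
\end{equation}
The limits are determined by the covariance, hence bilinear in $F,G$. They are nonnegative forms of rank at most one, so they factorize as stated.

In particular $\Cov(F,F\circ\tau_r)\to0$ in every state. The average of two states is a state, so any two states give the same mean to $F$. There is thus only one state, and $\P_N$ converges by Proposition \ref{prop:exist}.

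Let $\beta\ge2$. Choose a large $r=2^k$, put $r_0=re^{-T^{0.9}}$, and let $F=\cos(2\pi\int g(t)h(r_0t)\dd t)$, with $g$ a fixed smooth probability density on $[-1,1]$. As in \eqref{eq:gauss},
\[
\Cov(F,F\circ\tau_s)=(r_0/s)^{4/\beta}\big(c_g\cos(2\pi s)+o(1)\big),\qquad s\in[r,4r],
\]
with $c_g>0$. Hence $|A_r(F)|^2\gtrsim r_0^{2\gamma}$. The error \eqref{eq:cauchy} is uniform in $F$, so $A(F)\ne0$. The value of $B$ on $X([0,1])$ follows, after a choice of sign, from Theorem \ref{th:1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
Let $f,g$ be smooth cutoffs near two distinct points. Apply \eqref{eq:loop} repeatedly to $X(fe^{ik\cdot})X(ge^{ik'\cdot})$, with a field $\varphi$ equal to $1$ on the support of one cutoff and $0$ on the other. All $D_\varphi^j\cW[\varphi]$ have finite moments, so the expectation decays faster than any power of $|k|+|k'|$. Hence $\rho_T^{(2)}$ is smooth on $(0,\infty)$, with bounded derivative on $[10,\infty)$.

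Let $F=X(f)$, where $f\le2r^{10}$ is a smooth probability density on $[0,r^{-10}]$. Let $\tilde f$ be the primitive of $f$ times a cutoff on $[-1,1]$, and let $\varphi=1$ on $[-1,1]$. Then $F=D_\varphi X(\tilde f)+O(X([-1,1]))$. By \eqref{eq:loop}, $F$ is an observable of radius $2$. Moreover $\Cov(F,F\circ\tau_s)=\rho^{(2)}_T(s)+O(r^{-10})$. The argument leading to \eqref{eq:cauchy} gives the theorem, with $\mathfrak a=\lim2|A_r(F)|^2$ and with a factor $\alpha=\lim B_r(F)^2$ in the first term.

It remains to show $\alpha=1$ when $\beta\le2$. Take a nonzero bump $g\ge0$ on $[0,1]$. By Proposition \ref{prop:clt} and (S2), the covariance of $\nu(g(\cdot/r))$ and $\nu(g(\cdot/r-2))$ tends to
\[
-\frac1{\beta\pi^2}\iint\frac{g(x)g(y-2)}{(x-y)^2}\,\dd x\dd y .
\]
Our asymptotics give $\alpha$ times the same number.
\end{proof}

All the estimates are uniform for $W$ in a bounded set with common support. If $W_k\to W$, the proof of Proposition \ref{prop:exist} shows that the states of $W_k$ converge to the unique state of $W$. Testing Theorem \ref{th:1} against a smooth function near a large fixed $r$ gives the continuity claimed in Remark \ref{rem:amp}.

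\section{A priori bounds, proof of Proposition \ref{prop:exist}}\label{sec:apriori}
\subsection{Overcrowding}
Let $\mathsf c(y)=L/(\pi(L^2+y^2))$. Then $\log|\cdot|*\mathsf c-\log|\cdot|=v$ and $\int v=\pi L$. We have $|W*\mathsf c|\lesssim v/L$, and $v\ge\log L-C$ on the support of $W$. So we can fix $L$ such that $V-V*\mathsf c\ge\beta v/2$.

Work under $\P_N$, and let $U_i$ be the potential created by the particles other than $x_i$. Then
\begin{equation}\label{eq:mean}
\int\mathsf c(y)\big(U_i(x_i)-U_i(x_i+y)\big)\dd y\ge\frac\beta2q_i-C,
\end{equation}
where the constant comes from the mean density. For $\chi\ge0$, a change of variables gives
\begin{equation}\label{eq:jump}
\E\sum_i\chi(x_i)\int\mathsf c(y)e^{U_i(x_i)-U_i(x_i+y)}\dd y=\E\sum_i(\chi*\mathsf c)(x_i).
\end{equation}
Jensen's inequality yields the first bound in (S2), uniformly in $N$.

\subsection{The local law}
For $z=x+iy$ with $1\le y\le N$, set
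\[
\sm=\int\frac{\nu(\dd t)}{t-z},\qquad Z=\sm(\sm+2\pi i),\qquad S=y\sum_i\frac{n_i}{|x_i-z|^2},
\]
where $n_i\ge1$ counts the particles within the range of $W$ from $x_i$. The overcrowding bound gives $\|S\|_{L^p}\lesssim p^2$. Since $\Im(\sm+\pi i)>0$, we have $|Z|\ge\pi|\sm|$.

Use the loop equation on the circle with $\varphi(t)=\frac\pi N\cot\frac{\pi(t-z)}N$. The identity $(\cot a-\cot b)\cot(a-b)=-1-\cot a\cot b$ gives
\begin{equation}\label{eq:Z}
\cW[\varphi]=-\frac\beta2Z+O(S/y),\qquad|D_\varphi Z|+|D_\varphi\bar Z|\lesssim(1+|Z|)S/y^2 .
\end{equation}
Taking $Y=Z^{p-1}\bar Z^p$ for an integer $p$, we obtain
\begin{equation}\label{eq:moment}
\E|Z|^{2p}\lesssim y^{-1}\E\big[|Z|^{2p-1}S\big]+py^{-2}\E\big[|Z|^{2p-2}(1+|Z|)S\big].
\end{equation}
By H\"older's inequality, $\|\sm\|_{L^p}\lesssim p^3/y$. This also holds for $y<1$, because then $|\sm(x+iy)|\lesssim(1+|\sm(x+i)|)/y$. For a bump $f$ of scale $d\le N$, the Helffer--Sj\"ostrand formula gives
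\[
|\nu(f)|\lesssim d^{-3}\int_{\operatorname{supp}f}\int_0^dy^2|\sm(x+iy)|\,\dd y\,\dd x .
\]
This proves the second bound in (S2).

Tightness follows, and (S2) passes to limit points. By summation by parts, the force exerted on a bounded interval by the particles outside $[-D,D]$ is $O(D^{-1}\log D)$ in $L^2$, uniformly in $N$. Without these particles, the Gibbs density is an almost surely continuous function of the exterior. So (S1) passes to the limit, as in \cite{DHLM}. \qed

\subsection{Conditional bounds}
The gluing requires bounds without logarithmic loss under the laws $\P_\xi$. Let $\eps=1/100$ and
\[
K_i=1+\sup_j\frac{|u_j-u_i|+q_j}{\la j-i\ra^\eps}.
\]
\begin{Lemma}\label{lem:cond}
Let $\xi$ be a good boundary condition. Restrict all expectations to regular configurations. There is $C_1$ such that, for every $p$:
\begin{enumerate}
\item $\E_\xi|\nu(f)|^p\le C_p$ for bumps of scale $d$ at distance at least $T^{C_1}d$ from the walls;
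\item the average of $\E_\xi K_i^p$ over any $T^{C_1}$ or more consecutive labels, at distance at least $T^{C_1}$ from the walls, is at most $C_p$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $t$ be at distance $2D\ge T^C$ from the walls, with $C$ large. Identity \eqref{eq:jump} holds under $\P_\xi$ for $\chi(x)=\la x-t\ra^{-2}1_{|x-t|\le D}$, if $\mathsf c$ is restricted to $|y|\le D$. On regular configurations this restriction changes \eqref{eq:mean} by $\Op(1/D)$. Since $\chi*\mathsf c\lesssim\la\cdot-t\ra^{-2}$,
\[
\E_\xi\sum_i\chi(x_i)e^{\beta q_i/2}\le C\,\E_\xi\sum_i\chi(x_i)+C .
\]
A unit interval contains boundedly many particles with $q_i$ below a given constant. The other particles can be absorbed in the left side, which is therefore $O(1)$. It follows that all moments of $S$ are $O(1)$ for $z=t+iy$ with $1\le y\le D/T^C$.

Now take for $\varphi$ the function $1/(\cdot-z)$, smoothly cut off at distance $D$ from $t$. For the uncut function, \eqref{eq:W} equals $-\beta Z/2+O(S/y)$. The part removed is a sum of bumps of dyadic scales $d\ge D$ with coefficients $O(1/d)$, so it contributes $\Op(1/D)$. Hence \eqref{eq:Z} and \eqref{eq:moment} hold with $S$ replaced by $S+1$, and (1) follows as before.

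For (2), let $\hat K(t)=1+\sup_y\la y\ra^{-\eps/2}\big(|h(t+y)-h(t)|+\max_{|x_j-t-y|\le1}q_j\big)$. Its moments are $O(1)$: use the above bounds for $|y|\le T^C$ and regularity beyond. We have $K_i\lesssim\hat K(\lfloor x_i\rfloor)^C$, and $\xi$ determines $x_i$ up to $\Op(1)$. Summing over the possible values of $\lfloor x_i\rfloor$ gives (2).
\end{proof}

We also record how $u$ and $h$ are related. If $x_0\le0<x_1$, then $u_j=-h(x_j)$, and on regular configurations a summation by parts gives
\begin{equation}\label{eq:uh}
\int_0^t\big(u+h+\tfrac12\big)\prec1\qquad(|t|\le r^2).
\end{equation}
Shifting the labels by an integer $\Op(1)$ only changes the constant $\frac12$ by that integer.

\section{Unfolding a block}\label{sec:unfold}
Let $\zeta$ be a boundary condition for a block $(a,b)$. Let $\psi=\psi_\zeta$ be the harmonic extension of $u$ into $(a,b)$, and put $d(y)=1+\operatorname{dist}(y,\{a,b\})$. Let $K(\zeta)$ be the sum of the values of $K_i$ at the two walls, computed with the exterior labels only and without the terms $q_j$. By \eqref{eq:poisson}, $\psi(y)$ differs from the displacement of the nearest wall by $O(K(\zeta)d^\eps)$, and
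\begin{equation}\label{eq:psi}
|\psi^{(k)}(y)|\lesssim K(\zeta)\,d(y)^{\eps-k}\qquad(k\ge1,\ d(y)\ge2).
\end{equation}
Closer to the endpoints, $|\psi'|\lesssim K(\zeta)(d-1)^{-1/2}$. For regular $\zeta$ we also have $\psi^{(k)}\prec d^{-k}$ when $d\ge2$.

Let $d_*=CK(\zeta)^2$, and assume $d_*\le(b-a)/10$. This holds if $\zeta$ is regular and $b-a\ge T^C$. Define $\tilde\psi$ to equal $u$ beyond the walls, to be constant from each wall up to distance $d_*$ inside, and to equal $\psi$ from distance $2d_*$ on, with a smooth interpolation. It satisfies \eqref{eq:psi} between the walls, and $|\tilde\psi'|\le1/2$ there. Put $\cT_\zeta=\mathrm{id}+\tilde\psi$. The \emph{unfolded block} is $\mathbf y=(\cT_\zeta^{-1}x_i)_i$. It takes values in a simplex which does not depend on $\zeta$. Let $\Lambda_\zeta(\mathbf y)$ be the logarithm of its density under $\P_\zeta$.

\begin{Lemma}[Only the pressure remains]\label{lem:unfold}
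Let $\mathbf y$ be the unfolded block of a configuration $X$, whose own boundary condition need not be $\zeta$. Put $\Pi(z)=\Pi_{\lfloor z\rfloor}(X)$. Then
\[
\Lambda_\zeta(\mathbf y)=\Lambda^0(\mathbf y)+c(\zeta)+\int_a^b\psi'_\zeta(z)\Pi(z)\dd z+\mathcal E,\qquad|\mathcal E|\lesssim K^C .
\]
Here $\Lambda^0$ does not depend on $\zeta$. The number $K$ is the sum of the values of $K_i$ at the walls, for $X$ and for a configuration with boundary condition $\zeta$. If all configurations are regular, rearranging $m$ particles at distance at least $D\ge T^C$ from the walls changes $\mathcal E$ by $\Op(mD^{-4/3})$.
\end{Lemma}
\begin{proof}
Let $\Lambda^0$ be the log-density for the boundary condition $x_j=j$. Set
\[
\Gamma(y,t)=\log(1+\tilde\psi[y,t]),\qquad\Theta(y)=\sum_{j\in\Z}\Gamma(y,j),\qquad\mu=\sum_{i\text{ in the block}}(\delta_{y_i}-\delta_i).
\]
The function $\Theta$ is defined up to a constant, by symmetric summation of its derivative. The Jacobian and the logarithmic interactions contribute to $\Lambda_\zeta-\Lambda^0$ a constant plus
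\begin{equation}\label{eq:logpart}
\Big(1-\frac\beta2\Big)\mu(\log\cT_\zeta')+\frac\beta2(\mu\otimes\mu)(\Gamma)+\beta\mu(\Theta).
\end{equation}
We have $|y_i-i|\lesssim Kd(i)^\eps$. By \eqref{eq:psi}, the term of label $i$ in the first sum is $O(K^Cd(i)^{2\eps-2})$. For $y,t$ between the walls,
\[
|\partial_y\partial_t\Gamma(y,t)|\lesssim K^2\big(d(y)d(t)\big)^{\eps-3/2}.
\]
This follows from Taylor's formula if $|y-t|\le\max(d(y),d(t))/2$, and from differentiating the quotient otherwise. So the term $(i,j)$ in the second sum is $O(K^C(d(i)d(j))^{2\eps-3/2})$.

For the third sum, let $d=d(y)\ge CK^2$ and $\varrho=d+|y-j|$. Then $|\tilde\psi[y,j]|\lesssim K\varrho^{\eps-1}$ and $|\partial_y\tilde\psi[y,j]|\lesssim Kd^{\eps-1}/\varrho$. Therefore
\[
\Theta'(y)=\sum_j\partial_y\tilde\psi[y,j]+O(K^2d^{2\eps-2}).
\]
Since $\tilde\psi$ is linear on unit intervals beyond the walls and satisfies \eqref{eq:psi} between them, the trapezoidal rule replaces this sum by an integral with error $O(Kd^{\eps-2})$. The integral is
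\[
-\pi|\nabla|\tilde\psi(y)=-\pi|\nabla|(\tilde\psi-\psi)(y)=O(K^Cd^{-2}),
\]
because $\psi$ is harmonic. So the term of label $i$ is $O(K^Cd(i)^{3\eps-2})$ when $d(i)\ge CK^2$. There remain $O(K^2)$ labels near the walls, and each contributes $O(K^C)$. Indeed, the only singularity is the logarithm of the distance to a wall, and it is controlled by the value of $q_j$ at that wall. Hence \eqref{eq:logpart} is $O(K^C)$.

Finally, for $y_i,y_j$ at bounded distance from each other,
\[
W(y_j-y_i)-W(\cT_\zeta y_j-\cT_\zeta y_i)=\psi'(i)\,w(x_j-x_i)+O\big(K^Cd(i)^{3\eps-2}\big),
\]
where $x_i,x_j$ are the particles of $X$. Each $i$ has $O(K^Cd(i)^\eps)$ such neighbors, and the pairs near the walls contribute $O(K^C)$ in all. Summing gives the pressure term. The last assertion follows by keeping, in the above bounds, only the terms which involve a moved particle.
\end{proof}

\section{Gluing at bounded entropy cost}\label{sec:glue}
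The next section proves the following law of large numbers. There are $\varpi\prec1$ and $\kappa=c/\log T$ such that, on good configurations, any $\ell\le r$ consecutive particles in $[-2r^{3/2},2r^{3/2}]$ satisfy
\begin{equation}\label{eq:lln}
\frac1\ell\sum_i\Pi_i=\varpi+\Op(\ell^{-\kappa/2}).
\end{equation}
If $M$ is admissible for $n$ and $\ell=\sqrt n$, this error is $M$-small. Only case (b) below uses \eqref{eq:lln}, and the proof of \eqref{eq:lln} uses only case (a).

\begin{Prop}[Gluing]\label{prop:glue}
There are constants $c,C_2>0$ with the following property. Let $\xi,\xi'$ be good boundary conditions for the block $(-n_0,n_0)$. Assume one of:
\begin{itemize}
\item[(a)] $\ell=n\ge T^{C_2}$ and $n_0\ge T^{C_2}n$;
\item[(b)] $n_0=n+5\ell$ and $n/M^{11}\le\ell\le n$, with $M$ admissible for $n$.
\end{itemize}
Then there are $a\in[-n-2\ell,-n-\ell]$, $b\in[n+\ell,n+2\ell]$ and a coupling of $\P_\xi$ and $\P_{\xi'}$ under which the unfolded blocks $(a,b)$ coincide with probability at least $c$.
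\end{Prop}

Let $\Q=(\P_\xi+\P_{\xi'})/2$. Expectations and covariances in this section refer to $\Q$. Translating the two boundary conditions, we may assume that $u\prec1$ on $[-n_0,n_0]$. Fix an even $\varphi_0\in C_c^\infty(-1,1)$ with $\varphi_0(0)=1/\pi$. Put $\vartheta(t)=\cH\varphi_0(t)/t$ and $\vartheta_\ell=\ell^{-1}\vartheta(\cdot/\ell)$. The function $\vartheta$ is smooth, decays like $t^{-2}$, and has integral $1$ because $\cH^2=-1$.

\begin{Lemma}[Cancellation]\label{lem:key}
Let $\chi$ be $\ell^{-1}$ times a bump of scale $\ell$, supported in one of the two intervals of Proposition \ref{prop:glue}. Then
\[
\int\chi(z)\Cov\big(\Pi(z),\,u(z)-u*\vartheta_\ell(z)\big)\dd z=O(1).
\]
\end{Lemma}
\begin{proof}
Let $\varphi=\int_1^\ell\varphi_0(\cdot/d)\,\dd d/d$. This function is even and satisfies
\[
|\nabla|\varphi=\vartheta-\vartheta_\ell,\qquad|\varphi'(t)|\lesssim\la t\ra^{-1}.
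\]
For a label $i$ in the support of $\chi$, use the field $\varphi^i=\varphi(\cdot-x_i)$. Although it depends on $x_i$, its divergence is still $\sum_j(\varphi^i)'(x_j)$, since $\varphi'(0)=0$. So the loop equation holds for it. Its support stays between the walls on regular configurations, and a cutoff in $x_i$ costs a negligible error. Also $D_{\varphi^i}\Pi_i=O(K_i^C)$. Hence
\[
\E\big[(\Pi_i-\E\Pi_i)\,\cW[\varphi^i]\big]=O(\E K_i^C).
\]

Expand \eqref{eq:W} for each piece $\varphi_0((\cdot-x_i)/d)$, writing $x_j-x_i=j-i+u_j-u_i$. The last two terms of \eqref{eq:W} and all Taylor remainders are $O(K_i^Cd^{-1/2})$, which is integrable against $\dd d/d$. What remains is
\begin{align*}
\cW[\varphi^i]&=-\beta\pi\sum_j|\nabla|\varphi(j-i)\,(u_j-u_i)+\sum_j\varphi'(j-i)\Pi_j+O(K_i^C)\\
&=-\beta\pi\big(u(i)-u*\vartheta_\ell(i)\big)+\sum_j\varphi'(j-i)\Pi_j+O(K_i^C).
\end{align*}
Multiply by $\chi(i)(\Pi_i-\E\Pi_i)$, sum over $i$, and use Lemma \ref{lem:cond}(2). Replacing the integral by a sum also costs $O(1)$. So $\beta\pi$ times the integral in the statement is, up to $O(1)$,
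\[
\sum_{i,j}\chi(i)\varphi'(j-i)\Cov(\Pi_i,\Pi_j)=\frac12\sum_{i,j}\big(\chi(i)-\chi(j)\big)\varphi'(j-i)\Cov(\Pi_i,\Pi_j).
\]
Here we used that $\varphi'$ is odd. The coefficients on the right are $O(\ell^{-2})$, and $i,j$ range over $O(\ell)$ labels. By Lemma \ref{lem:cond}(2) the sum is $O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
Let $X,X'$ be independent with law $\Q$. For the block $(a,b)$, let $\zeta,\zeta'$ be their boundary conditions and $\mathbf y,\mathbf y'$ their unfolded blocks. Exchanging $\mathbf y$ and $\mathbf y'$ multiplies the conditional density by $e^{-\Delta}$, where
\[
\Delta=\Lambda_\zeta(\mathbf y)+\Lambda_{\zeta'}(\mathbf y')-\Lambda_\zeta(\mathbf y')-\Lambda_{\zeta'}(\mathbf y).
\]
If one of the unfoldings is undefined, we exchange nothing and set $\Delta=0$. Then $\E e^{-\Delta}=1$. We claim that for some $a,b$,
\begin{equation}\label{eq:entropy}
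\E\big[\Delta\,1_{X,X'\text{ regular}}\big]\le C .
\end{equation}
Granting this, the positive part of $\Delta$ has bounded mean on the regular event. Since $\P_\xi\otimes\P_{\xi'}\le4\,\Q\otimes\Q$, we have $\Delta\le C'$ with probability at least $1/2$ under $\P_\xi\otimes\P_{\xi'}$. Perform the exchange with probability $\min(1,e^{-\Delta})$. This Metropolis step preserves $\P_\xi\otimes\P_{\xi'}$. The old first configuration and the new second one form the required coupling.

To prove \eqref{eq:entropy}, average $a$ and $b$ with smooth probability densities $\chi_-$ and $\chi_+$ of scale $\ell$ on the two intervals. By Lemmas \ref{lem:unfold} and \ref{lem:cond}(2), the averaged left side is
\[
2\int\Cov\big(\Pi(z),\Psi(z)\big)\dd z+O(1),\qquad\Psi(z)=\iint\chi_-(a)\chi_+(b)1_{a<z<b}\,\psi'(z)\,\dd a\dd b .
\]
Let $k(z,t)$ be the same average of $\sP_{(a,b)}(z,t)$. For $t<z$, the substitution $a=t+\tau(z-t)$ gives
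\[
k(z,t)=\frac1\pi\int_0^1\chi_-(t+\tau(z-t))\sqrt{\frac{1-\tau}\tau}\,\dd\tau\ \int_0^\infty\chi_+(z+x)\sqrt{\frac x{x+z-t}}\,\dd x .
\]
Where the integrands do not vanish, $x+z-t\ge2n$. The case $t>z$ is symmetric. So $k$ is smooth up to the diagonal from each side, with limits $\chi_-(z)/2$ and $\chi_+(z)/2$. It vanishes for $|z|>3n$, and off the diagonal
\begin{equation}\label{eq:k}
|\partial_z^i\partial_t^jk(z,t)|\lesssim(n/\ell)^C\,n^{1-i}(n+|t|)^{-2-j}.
\end{equation}
Differentiate $\int k(z,t)u(t)\dd t$ in $z$, and use that $\psi=u$ at $a$ and $b$. With $\chi=(\chi_+-\chi_-)/2$ we find
\[
\Psi=\chi\,(u-u*\vartheta_\ell)+U,\qquad U(z)=\chi(z)\,u*\vartheta_\ell(z)+\int\partial_zk(z,t)u(t)\dd t .
\]
Lemma \ref{lem:key} handles the first term. Note that $U$ is unchanged when a constant is added to $u$.

In case (a), it follows that $nU(z)=\int f'u$ for a Lipschitz function $f$ vanishing at infinity, smooth except for a corner at $z$. By \eqref{eq:uh}, $nU(z)=\nu(f)+\Op(1/n)$. By \eqref{eq:k}, $f$ is a sum of bumps of dyadic scales $d$ with coefficients $O(\min(d/n,n/d))$, up to a term $O(1/n)$ supported in a unit interval. Apply Lemma \ref{lem:cond}(1) for $d\le T^{C_2/2}n$ and regularity for larger $d$. If $C_2$ is large, this gives $\E U(z)^2\lesssim n^{-2}$. Hence $\int\Cov(\Pi,U)=O(1)$.

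In case (b), \eqref{eq:k} gives $U\prec M^C/n$ and $U'\prec M^C/n^2$ on regular configurations. By \eqref{eq:lln}, $\int(\Pi-\varpi)U$ is $M$-small, whether $U$ is computed from the same sample as $\Pi$ or from an independent one. So $\int\Cov(\Pi,U)$ is $M$-small.
\end{proof}

We shall use the coupling as follows. When it succeeds, the block $(a,b)$ of the second configuration is the image of that of the first under $\Phi=\cT_{\zeta'}\circ\cT_\zeta^{-1}$. Let $\eta,\eta'$ be the two boundary conditions for a smaller block. Then
\begin{equation}\label{eq:tilt}
\P_{\eta'}\ \text{is the image under $\Phi$ of $\P_\eta$ tilted by }e^{\Lambda},\qquad\Lambda=(\Lambda_{\zeta'}-\Lambda_\zeta)(\mathbf y).
\end{equation}

\section{The pressure, proof of Proposition \ref{prop:clt}}\label{sec:pressure}
\subsection{Proof of \eqref{eq:lln}}
Let $\omega(m)$ be the oscillation of $\E_\xi\Pi_0$ over good boundary conditions for the block $(-m,m)$, with arbitrary labelling and location. Trivially $\omega(m)\prec1$. Let $\mathsf b=T^{C_3}$ with $C_3$ large, and let $m\ge\mathsf b$.

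Apply Proposition \ref{prop:glue}(a) with $n=\mathsf bm$ and $n_0=\mathsf b^2m$. Let $\eta,\eta'$ be the resulting boundary conditions for $(-m,m)$. Whether or not the coupling succeeds, $|\E_\eta\Pi_0-\E_{\eta'}\Pi_0|\le\omega(m)$. When it succeeds we use \eqref{eq:tilt}. On the small block $\psi_\zeta',\psi'_{\zeta'}\prec1/n$. So $\Phi$ changes $\Pi_0$ by $\Op(1/n)$. By Lemma \ref{lem:unfold}, rearranging the labels in $(-k,k)$, $k\le m$, changes $\Lambda$ by $\Op(k/n)$. The martingale decomposition of Lemma \ref{lem:cov}, along the blocks $(-k,k)$, now gives
\[
\omega(\mathsf b^2m)\le(1-c)\,\omega(m)+\frac{T^C}{\mathsf b}\Big(\frac1m+\sum_{k\le m\text{ dyadic}}\frac km\,\omega(k)\Big),
\]
with $C$ independent of $C_3$. Fix $C_3>C+1$. Then choose $\kappa=c'/\log T$ so small that $\mathsf b^{-2\kappa}\ge1-c/2$. Induction gives $\omega(m)\prec m^{-\kappa}$ for $m\le r$. Consequently there is a number $\varpi$ with $\E_\xi\Pi_0=\varpi+\Op(m^{-\kappa})$ for all these boundary conditions.

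Now condition on $\cF_{r^2}$ and reveal the particles from left to right. Let $m=\sqrt\ell$; we may assume $\ell\ge T^C$. Replace $\Pi_i$ by $\varpi$ when it exceeds a large power of $T$ or involves a particle more than $m$ labels away. This never happens on regular configurations. The resulting variable is known once the particle $i+m$ is revealed. On good configurations, its conditional mean given the particles up to $i-m$ is $\varpi+\Op(m^{-\kappa})$. Azuma's inequality in each residue class modulo $2m$ bounds the average of the centered terms by $\Op(\ell^{-1/4})$, outside probability $e^{-T^{11}}$. A union bound proves \eqref{eq:lln}. \qed

\subsection{Proof of Proposition \ref{prop:clt}}
Put $\varphi=\sG_Rg$, so that $\int g(h-h^R)=\int h\,|\nabla|\varphi$. The function $|\nabla|\varphi$ has at worst finitely many inverse square root singularities, and tails $O(M^CR/t^2)$. Contract $\varphi$ slightly towards the origin and mollify it, both at the scale $R/M^{k'}$. This changes $\int h|\nabla|\varphi$ and $\la\varphi,|\nabla|\varphi\ra$ by $\Op(M^{C-k'/2})$, where $C$ does not depend on $k'$. As $k'$ is arbitrary, we may assume that $\varphi$ is $M^{C}$ times a bump of scale $2R$ supported in $(-R,R)$.

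Let $Y=\int h|\nabla|\varphi$ and $\sigma^2=\la\varphi,|\nabla|\varphi\ra/(\beta\pi)$. By \eqref{eq:lln} on groups of $\sqrt R$ particles, $\sum_i\varphi'(x_i)\Pi_i$ differs from $\varpi\,\nu(\varphi')$ by an $M$-small amount, so it is itself $M$-small. Hence, up to $M$-small errors,
\[
\cW[\varphi]=\beta\pi Y,\qquad D_\varphi Y=-\sum_i\varphi(x_i)|\nabla|\varphi(x_i)=-\beta\pi\sigma^2 .
\]
By \eqref{eq:loop}, the function $f(t)=\E[e^{itY}\mid\cF_R]$ solves $f'=-t\sigma^2f$ on $[0,1]$, up to an $M$-small error. Integrating gives the claim. \qed

\section{Expansion of an observable, proof of Proposition \ref{prop:ope}}\label{sec:ope}
In the two lemmas below, $F$ is an observable of radius $r_0$, the number $M$ is admissible for $n$, and $n\ge M^2r_0$. We assume that $|F_m|\le\Omega(m)=C_*(r_0/m)^\gamma$ on good configurations for $r_0\le m\le n$, with some $C_*\ge1$.

\begin{Lemma}[Only the phase and the strain matter]\label{lem:forget}
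Consider two good configurations whose values of $\theta_n$ modulo $1$, and of $n\dot\theta_n$, differ by at most $M^{-3}$. Then their values of $F_n$ differ by $\Op(\Omega(n)/M)$.
\end{Lemma}
\begin{proof}
For a block with endpoints near $\pm n$, call $(\psi(0),n\psi'(0))$ the \emph{datum} of its boundary condition. By \eqref{eq:poisson}, moving the endpoints by $\delta$ changes the datum of a regular configuration by $\Op(\sqrt{\delta/n})$. Let $n_0=n-\sqrt n$, and use labels determined by $\cF_n$, with $u\prec1$. By \eqref{eq:uh}, the datum for $(-n_0,n_0)$ is $-(\theta_n+\frac12,n\dot\theta_n)+\Op(n^{-1/4})$, up to an integer in the first coordinate which depends on the labelling. We choose the two labellings so that the data differ by $O(M^{-3})$. It then suffices to compare $\E_\xi F$ and $\E_{\xi'}F$ for good boundary conditions of this block with such data.

Put $\ell=n/M^{10}$ and $n_k=n_0-5k\ell$ for $k\le k_*=C\log M$. Let $o_k$ be the supremum of $|\E_\xi F-\E_{\xi'}F|$ over good boundary conditions for $(-n_k,n_k)$ whose data differ by at most $C(k+1)M^{-3}$. Then $o_{k_*}\lesssim\Omega(n)$. We show that
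\begin{equation}\label{eq:doeblin}
o_k\le(1-c)\,o_{k+1}+\Op(\Omega(n)/M),
\end{equation}
which proves the lemma. Apply Proposition \ref{prop:glue}(b), and let $\eta,\eta'$ be the resulting boundary conditions for $(-n_{k+1},n_{k+1})$. Their data have moved by $\Op(M^{-5})$, so $|\E_\eta F-\E_{\eta'}F|\le o_{k+1}$. It remains to bound this difference by $\Op(\Omega(n)/M)$ when the coupling succeeds.

We use \eqref{eq:tilt}. Let $E$ be the set of configurations with boundary condition $\eta$ which are regular and satisfy \eqref{eq:lln} with $\sqrt n$ in place of $\ell$, both with enlarged constants. The data of $\zeta$ and $\zeta'$ differ by $O(M^{-2})$, and second derivatives are $\Op(n^{-2})$ near the origin. So
\begin{equation}\label{eq:close}
\psi_{\zeta'}-\psi_\zeta\prec M^{-2},\qquad\psi_{\zeta'}'-\psi_\zeta'\prec\frac1{nM}\qquad\text{for }|z|\prec n/M .
\end{equation}

First, $\Lambda$ has modulus $\Op(1/M)$ at scale $n$ on $E$. Indeed, a rearrangement in $[-m,m]$ changes the error terms of Lemma \ref{lem:unfold} by $\Op(m\ell^{-4/3})$. If $m\le n/M$, it changes the pressure term by $\Op(m/(nM))$, by \eqref{eq:close}. If $m>n/M$, the change in the pressure term is $M$-small by \eqref{eq:lln}, because $\psi_{\zeta'}'-\psi'_\zeta$ is smooth at the scale $\ell$ on the smaller block.

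Next we remove the action of $\Phi$ on $F$. Let $\hat\varphi$ be $\Phi^{-1}-\mathrm{id}$ times a smooth cutoff on $|x|\le n/M$, equal to one on half of this interval. By \eqref{eq:close}, $\hat\varphi$ is $\Op(M^{-2})$ times a bump of scale $2n/M$. Put $\hat\Phi_t=\mathrm{id}+t\hat\varphi$. The map $\Phi\circ\hat\Phi_1$ is the identity on $[-r_0,r_0]$, so it does not change $F$. Up to a constant, the log-density with respect to $\P_\eta$ of the pull-back of $\P_{\eta'}$ by this map is
\[
\Lambda(\hat\Phi_1X)+\int_0^1\cW\big[\hat\varphi\circ\hat\Phi_t^{-1}\big](\hat\Phi_tX)\,\dd t .
\]
By the remark after \eqref{eq:Wreg}, the integral also has modulus $\Op(1/M)$ at scale $n$. Our maps preserve regularity and \eqref{eq:lln} up to constants. So $E$ has negligible complement under both $\P_\eta$ and the pull-back. Lemma \ref{lem:cov} gives the required bound, and \eqref{eq:doeblin} follows.
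\end{proof}

\begin{Lemma}[One change of scale]\label{lem:step}
Suppose $M=\lambda^{10}$ and $R=\lambda n\le r$. On good configurations,
\[
F_R=c_0\dot\theta_R+2\Re\big(c_1e^{2\pi i\theta_R}\big)+\Op\big(\Omega(n)\lambda^{-2\gamma}\big),
\]
with deterministic $|c_0|\lesssim n\Omega(n)$ and $|c_1|\le\Omega(n)\lambda^{-2/\beta}$. In particular $F_R\prec\Omega(R)$.
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:forget}, $F_n=f(\theta_n,n\dot\theta_n)+\Op(\Omega(n)/M)$ on good configurations. Here $f$ is a deterministic function on $\R/\Z\times\R$, bounded by $\Omega(n)$, which is constant on each of $\Op(M^6)$ rectangles and zero elsewhere.

By Proposition \ref{prop:clt} and \eqref{eq:green}, given $\cF_R$ the variables $\theta_n-\theta_R$ and $n(\dot\theta_n-\dot\theta_R)$ are approximately independent centered Gaussians, with variances
\[
\frac{\log\lambda}{\beta\pi^2}\qquad\text{and}\qquad\sigma^2=\frac{1-\lambda^{-2}}{2\beta\pi^2}.
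\]
The characteristic function is controlled at frequencies up to any power of $M$. So the error on the probability of each rectangle is $M$-small. Hence $F_R=\E[F_n\mid\cF_R]$ is, up to $\Op(\Omega(n)/M)$, the integral of $f(\theta,y)$ against
\[
\Big(\sum_{k\in\Z}\lambda^{-2k^2/\beta}e^{2\pi ik(\theta-\theta_R)}\Big)\,g_\sigma(y-n\dot\theta_R),
\]
where $g_\sigma$ is the Gaussian density. Since $n\dot\theta_R\prec1/\lambda$, this kernel equals
\[
g_\sigma(y)\Big(1+2\lambda^{-2/\beta}\cos2\pi(\theta-\theta_R)+\frac{y\,n\dot\theta_R}{\sigma^2}\Big)
\]
up to an error $\Op(\lambda^{-8/\beta}+\lambda^{-1-2/\beta}+\lambda^{-2})=\Op(\lambda^{-2\gamma})$ in $L^1$.

This gives the expansion with an additional constant term. To see that this constant is within the error, take expectations. We have $\E F_R=\E\dot\theta_R=0$. Also $\E e^{2\pi i\theta_R}\prec R^{-1/2}$, by stationarity and because $\theta_R\circ\tau_{1/2}\equiv\theta_R+\frac12+\Op(R^{-1/2})$ modulo $1$.
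\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ope}]
First take $\lambda=e^{T^{1/2}}$. For $r_0\le m\le\lambda e^{T^{0.6}}r_0$, the trivial bound $F_m\prec1$ gives $|F_m|\le C_*(r_0/m)^\gamma$ with $C_*=T^C\lambda e^{T^{0.6}}$. The number $\lambda^{10}$ is admissible for all $n\in[e^{T^{0.6}}r_0,r]$. So Lemma \ref{lem:step} extends the range of $m$ by a factor $\lambda$, at the price of multiplying $C_*$ by $T^C$. After at most $T^{1/2}$ steps we reach $m=r$, with $C_*\le e^{2T^{0.6}}$. This is the first assertion.

Then apply Lemma \ref{lem:step} once more, with $\lambda=e^{T^{0.8}}$ and $n=R/\lambda$, where $R=re^{-T^{0.7}}$. Its hypotheses hold because $r_0\le re^{-T^{0.9}}$. Since $\Omega(n)=\lambda^\gamma\Omega(R)$, this is the second assertion.
\end{proof}

\end{document}
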